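\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\dvg}{\operatorname{div}}
\newcommand{\osc}{\operatornamewithlimits{osc}}
\newcommand{\capp}{\operatorname{cap}_p}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\vp}{\varphi}

\begin{document}
\title{Sharp Boundary Estimates for Degenerate and Singular Parabolic Diffusion Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For parabolic equations of $p$-laplacian type with measurable coefficients and $p>\frac{2N}{N+1}$, we bound the decay of solutions at a lateral boundary point of a cylinder by the exponential of the Wiener integral, with no remainder term. A lower bound of the same form holds wherever the complement has small capacity density. The range of $p$ is exact: for $1<p\le\frac{2N}{N+1}$, a Wiener point can be a point of discontinuity, even for an arbitrarily small perturbation of the $p$-laplacian.
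\end{abstract}

\section{Introduction}
Fix an open set $E\subset\rr^N$ and a time $T>0$, and write
\[
E_T=E\times(0,T],\qquad S_T=\partial E\times(0,T].
\]
This paper concerns the behaviour near $S_T$ of solutions to
\begin{equation}\label{eq}
u_t-\dvg\bA(x,t,u,Du)=0\quad\text{weakly in }E_T.
\end{equation}
Here $p>1$, and all we ask of the measurable vector field $\bA$ is that
\begin{equation}\label{struct}
\bA(x,t,u,\xi)\cdot\xi\ge C_o|\xi|^p,\qquad|\bA(x,t,u,\xi)|\le C_1|\xi|^{p-1}
\end{equation}
for two constants $0<C_o\le C_1$. The numbers $\{p,N,C_o,C_1\}$ are called the data, and
\[
p_*=\frac{2N}{N+1}
\]
is the critical exponent.

A local weak sub(super)-solution in a cylinder $\Omega\times I$ is a function $u$ in $C(I;L^2_{\loc}(\Omega))\cap L^p_{\loc}(I;W^{1,p}_{\loc}(\Omega))$ for which the left-hand side of \eqref{eq} is a non-positive (non-negative) distribution. Given a datum $g$ in $L^p(0,T;W^{1,p}(E))\cap C(\overline E\times[0,T])$, a weak solution to the Cauchy--Dirichlet problem is a function $u\in C([0,T];L^2(E))\cap L^p(0,T;W^{1,p}(E))$ such that
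\begin{equation}\label{CD}
\left\{\begin{aligned}
&u\text{ is a local weak solution to \eqref{eq}},\\
&(u-g)(\cdot,t)\in W^{1,p}_o(E)\quad\text{for a.e. }t\in(0,T],\\
&u(\cdot,0)=g(\cdot,0).
\end{aligned}\right.
\end{equation}
Bounded solutions have a representative which is continuous in $E_T$ \cite{DB}, and we always use it. No regularity of $\partial E$ is assumed.

Let $K_\rho(y)$ be the open cube $y+(-\rho,\rho)^N$. For $(x_o,t_o)\in S_T$ define
\[
\delta(\rho)=\frac{\capp\big(\overline K_\rho(x_o)\setminus E,\,K_{\frac32\rho}(x_o)\big)}{\capp\big(\overline K_\rho(x_o),\,K_{\frac32\rho}(x_o)\big)},
\qquad
W(\rho,R)=\int_\rho^R[\delta(s)]^{\frac1{p-1}}\frac{ds}s .
\]
If $W(0,1)=\infty$, then $x_o$ is called a \emph{Wiener point}. We use the cylinders
\begin{align*}
Q_R(\omega)&=K_R(x_o)\times(t_o-\omega^{2-p}R^p,t_o],\\
Q_{\rho,R}(\omega)&=K_\rho(x_o)\times(t_o-\tfrac12\omega^{2-p}R^p,t_o],
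\end{align*}
always with the understanding that $\omega>0$ and $\omega^{2-p}R^p\le t_o$. The height of $Q_{\rho,R}(\omega)$ does not depend on $\rho$.

The first result is the upper bound.

\begin{theorem}\label{T1}
Let $p>p_*$. There are constants $\gamma\in(0,1)$ and $C>1$, depending only on the data, with the following property. Let $u$ be a bounded weak solution to \eqref{CD}. If $k\ge\sup_{Q_R(\omega)\cap S_T}g$ and $u\le k+\omega$ in $Q_R(\omega)\cap E_T$, then
\begin{equation}\label{up}
\sup_{Q_{\rho,R}(\omega)\cap E_T}u\le k+C\omega\, e^{-\gamma W(\rho,R)}\qquad\text{for all }0<\rho\le R.
\end{equation}
Consequently, if $\osc_{Q_R(\omega)\cap E_T}u\le\omega$, then
\begin{equation}\label{osc}
\osc_{Q_{\rho,R}(\omega)\cap E_T}u\le 2C\omega\, e^{-\gamma W(\rho,R)}+\osc_{Q_R(\omega)\cap S_T}g\qquad\text{for all }0<\rho\le R.
\end{equation}
\end{theorem}

The second result is a lower bound of the same form. It needs no boundary condition.

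\begin{theorem}\label{T2}
Let $p_*<p\le N$. There are constants $\delta_o,\nu\in(0,1)$ and $\Gamma>1$, depending only on the data, with the following property. Let $u\ge0$ be a local weak super-solution in $Q_R(\omega)\cap E_T$ such that
\[
\big|[u<2\omega]\cap Q_R(\omega)\cap E_T\big|\le\nu\,|Q_R(\omega)|.
\]
If $0<\rho\le\frac12R$ and $\delta(s)\le\delta_o$ for all $s\in[\rho,R]$, then
\begin{equation}\label{low}
u(\cdot,t_o)\ge\tfrac14\,\omega\, e^{-\Gamma W(\rho,R)}
\end{equation}
on a subset of $K_\rho(x_o)\cap E$ of measure at least $\frac12|K_\rho(x_o)|$.
\end{theorem}

Some smallness of $\delta$ is needed here: the right-hand side of \eqref{low} is bounded below by a power of $\rho$, while solutions can decay faster than any power in a thin cusp. Where $\delta$ is small, the two theorems show that \eqref{up} is optimal, apart from the values of the constants, for every domain and every equation.

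\begin{corollary}\label{C1}
Let $E$ be bounded, $p_*<p\le N$, $2^{p-2}R^p\le t_o$, and $\delta\le\delta_o$ on $(0,R]$. There is a Lipschitz datum $g=g(t)$, vanishing near $t_o$, such that every weak solution to \eqref{CD} satisfies
\[
\tfrac18\,e^{-\Gamma W(\rho,R)}\le\sup_{K_\rho(x_o)\cap E}u(\cdot,t_o)\le C'e^{-\gamma W(\rho,R)}\qquad\text{for all }0<\rho\le\tfrac12R,
\]
where $C'$ depends only on the data.
\end{corollary}

\begin{corollary}\label{C2}
Let $E$ be bounded and $p>p_*$. If $x_o$ is a Wiener point, then every bounded weak solution to \eqref{CD} tends to $g(x_o,t_o)$ at $(x_o,t_o)$. If it is not, there is a Lipschitz datum for which no weak solution does so.
\end{corollary}

Solutions exist, for instance, when $\bA=\bA(x,t,\xi)$ is continuous and monotone in $\xi$ \cite{Lions}. The third result shows that the range of $p$ in Theorem~\ref{T1} and Corollary~\ref{C2} cannot be enlarged.

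\begin{theorem}\label{T3}
Let $1<p\le p_*$, and consider \eqref{CD} with
\[
T=1,\qquad\bA=a(x,t)|\xi|^{p-2}\xi,\qquad g(x,t)=t(1-|x|^2).
\]
\begin{itemize}
\item[(i)] For every $\varepsilon\in(0,1)$ there are a bounded domain $E$, having the origin as a Wiener point, and a measurable coefficient with $|a-1|\le\varepsilon$, such that the solution satisfies $0\le u\le1$ and
\begin{equation}\label{fail}
\liminf_{E\ni x\to0}u(x,1)\le\tfrac12<1=g(0,1).
\end{equation}
\item[(ii)] If $p<p_*$, then for every $q_o>0$ there are a bounded domain with $\int_0^1[\delta(s)]^{q_o}\frac{ds}s=\infty$ at the origin, and a measurable coefficient lying between two positive constants, for which \eqref{fail} holds.
\end{itemize}
\end{theorem}

\subsection{Novelty and Significance}
In the elliptic theory, the analogue of \eqref{up} is due to Maz'ya \cite{Maz} and to Gariepy and Ziemer \cite{GZ}, and the necessity of Wiener's condition is due to Kilpel\"ainen and Mal\'y \cite{KM}. Both hold for all $p>1$. For parabolic equations with $p=2$, see Ziemer \cite{Z} and I.~V.~Skrypnik \cite{IVS}.

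Our starting point is the theorem of Gianazza and Liao \cite{GL}. For $p>2$, and at a Wiener point, they bound the oscillation at scale $\rho$ by
\[
\omega_o\,e^{-\gamma W(\rho,R)}+\osc g+\bar\gamma R^{\frac\epsilon{p-2}}.
\]
Here $\epsilon\in(0,1)$, and the oscillations $\omega_o$ of $u$ and $\osc g$ of the datum are taken over a cylinder of height comparable to $[\delta(R)]^{\frac{2-p}{p-1}}R^{p-\epsilon}$. Theorem~\ref{T1} dispenses with the remainder, with the enlarged cylinder, and with the divergence of the integral, at the price of the factor $C$. The choice $\omega=\max\{\omega_o,R^{\epsilon/(p-2)}\}$ recovers their bound for small $\rho$, up to constants, with the remainder now multiplied by $e^{-\gamma W(\rho,R)}$. For $p_*<p<2$, a related estimate was proved by Gianazza, Liao and Lukkari \cite{GLL}, assuming that $\bA$ is monotone in $\xi$ and Lipschitz in $u$. Theorem~\ref{T1} needs neither assumption.

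The reduction at a single scale in Section~\ref{S3} follows the scheme of \cite{GZ,GLL,GL}; it is the iteration that changes. Instead of selecting a subsequence of scales as in \cite{Sk1,GL}, we skip scales whose total contribution is bounded. A related observation is used in \cite{AP}.

We know of no earlier parabolic lower bound of the form \eqref{low}. Its qualitative consequence has predecessors. I.~I.~Skrypnik obtained Wiener criteria in cylinders for classes of degenerate and super-critical singular equations, under further structural restrictions \cite{Sk1,Sk2,Sk3}. Recently Avelin and Parviainen \cite{AP} characterized the regular points of arbitrary bounded open sets in space-time, for the prototype equation $u_t=\Delta_pu$ with $p>p_*$, $p\neq2$. Theorem~\ref{T2} is restricted to cylinders, but it is quantitative and uses only \eqref{struct}. Its proof relies on the test functions of \cite{KM} and on capacitary cut-offs as in \cite{Maly}. For earlier parabolic versions of the Kilpel\"ainen--Mal\'y iteration, see \cite{LSS}.

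For $1<p\le p_*$, Gianazza and Liao \cite{GL2} proved a decay estimate in which $\frac1{p-1}$ is replaced by a larger exponent $q_o$ depending on the data. They suggested that this loss is technical, and that $q_o=\frac1{p-1}$ might be attainable. In support of this, Wiener points are regular for the prototype equation for every $p>1$ \cite{KL,BBGP}. Theorem~\ref{T3} gives a negative answer, within the class of equations considered in \cite{GL2}. For $p<p_*$ it also shows that no exponent independent of $C_1/C_o$ can work. We do not determine the best $q_o$ for a given ratio $C_1/C_o$, nor whether Wiener's condition is necessary for general equations when $p\le p_*$.

Sections~\ref{S2} and \ref{S3} contain the tools. The three theorems are proved in Sections~\ref{S4}, \ref{S5} and \ref{S6}, and the corollaries at the end of Section~\ref{S5}.

\section{Preliminaries}\label{S2}
We take $x_o=0$, write $K_\rho=K_\rho(0)$, and set
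\[
A(\rho)=[\delta(\rho)]^{\frac1{p-1}}\in[0,1].
\]
The letters $C$ and $c$ denote positive constants depending only on the data, unless stated otherwise.

In Sections~\ref{S2}--\ref{S5}, a sub(super)-solution means a local weak one, for some vector field satisfying \eqref{struct}. If $u$ is a super-solution, then so are $\min\{u,k\}$ and $d^{-1}u(\rho x,d^{2-p}\rho^pt)$, while $(k-u)_+$ is a sub-solution \cite[Chapter~3]{DGV}. Test functions involving the solution are justified by Steklov averages.

The first lemma is \cite[Lemma~2.1]{GLL}; see also \cite[Lemma~3.1]{GL} and the detailed proof in \cite[\S2.2]{GL2}.

\begin{lemma}\label{Lext}
Let $u$ be a bounded weak solution to \eqref{CD}, let $Q=K_r\times I$ with $I\subset(0,T]$ an interval, and let $k\ge\sup_{Q\cap S_T}g$. The function $w=(u-k)_+$, extended by zero outside $E_T$, is a sub-solution in $Q$, and
\begin{equation}\label{vanish}
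\zeta w(\cdot,t)\in W^{1,p}_o(E)\quad\text{for all }\zeta\in C_o^\infty(K_r)\text{ and a.e. }t\in I.
\end{equation}
\end{lemma}

Next we observe that a given super-solution can always be regarded as a super-solution to a monotone equation. For $p=2$ this device is familiar from the elliptic theory; see for example \cite{IS}.

\begin{lemma}\label{Lfreeze}
Let $v$ be a super-solution for $\bA$. There is a measurable field $\tilde\bA(x,t,\xi)$, continuous and monotone in $\xi$, which satisfies \eqref{struct} with constants depending only on the data, and such that $\tilde\bA(x,t,Dv)=\bA(x,t,v,Dv)$ a.e. If $p=2$, it is linear in $\xi$.
\end{lemma}
\begin{proof}
Where $Dv=0$, put $\tilde\bA=|\xi|^{p-2}\xi$. Elsewhere let $e=Dv/|Dv|$ and $b=|Dv|^{1-p}\bA(x,t,v,Dv)$, so that $b\cdot e\ge C_o$ and $|b|\le C_1$. With $\xi^\perp=\xi-(\xi\cdot e)e$, put
\[
\Phi(\xi)=\frac1p\Big[(b\cdot e)^{1-p}|b\cdot\xi|^p+|\xi^\perp|^p\Big],\qquad\tilde\bA=D_\xi\Phi.
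\]
The function $\Phi$ is convex and $C^1$, with $|D_\xi\Phi|\le C|\xi|^{p-1}$ and $D_\xi\Phi(Dv)=|Dv|^{p-1}b$. Since $C_o|\xi\cdot e|\le|b\cdot\xi|+C_1|\xi^\perp|$, we also have $\tilde\bA\cdot\xi=p\Phi\ge c|\xi|^p$.
\end{proof}

We use the weak Harnack inequality in the following form.

\begin{theorem}\label{WH}
Let $p>p_*$. There are $c_o>0$, $\eta_o\in(0,1)$ and $L\ge2$, depending only on the data, with the following property. If $v\ge0$ is a bounded super-solution in $K_{L\rho}\times[s,t]$, and
\[
\frac1{|K_\rho|}\int_{K_\rho}v(x,s)\,dx\ge m>0,\qquad\tfrac34c_o\,m^{2-p}\rho^p<t-s<c_o\,m^{2-p}\rho^p,
\]
then $v(\cdot,t)\ge\eta_om$ a.e. in $K_\rho$.
\end{theorem}

Suppose first that the average equals $m$, that $v$ is defined for all later times, and that $\bA=\bA(x,t,\xi)$ is monotone. Then the statement is Kuusi's theorem \cite{Ku} for $p>2$, and \cite[Proposition~3.1]{GLL} for $p_*<p<2$. For linear equations with $p=2$, it follows by comparison from Aronson's lower bound for the Green function \cite{Ar}.

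The general case reduces to this one. Replacing $v$ by $\min\{v,k\}$ for a suitable $k$ gives the average the prescribed value; this also allows one to pass between balls and cubes. Then we continue $v$ beyond the time $t$ by the solution to $v_t=C_o\Delta_pv$ with zero lateral values. Finally we apply Lemma~\ref{Lfreeze}. As $v$ is continuous in time with values in $L^2_{\loc}$, there are no exceptional times.

We also need the embedding \cite[Chapter~I, Proposition~3.1]{DB}: if $r\ge1$ and $f$ vanishes on the lateral boundary of a cylinder, then
\begin{equation}\label{emb}
\iint|f|^{p(1+\frac rN)}dxdt\le C(N,p,r)\iint|Df|^p\,dxdt\,\Big(\sup_t\int|f|^r\,dx\Big)^{\frac pN}.
\end{equation}
For $p>p_*$ we have $p-2+\frac pN>0$, and we fix
\[
\epsilon=\min\Big\{\frac1{2N},\,\frac{p-1}2,\,p-2+\frac pN\Big\},\qquad\beta=p-1-\epsilon,\qquad q=\beta+\frac pN.
\]
These exponents satisfy
\begin{equation}\label{expo}
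q\ge1,\qquad q\ge(1+\epsilon)(p-1),\qquad q<\frac{N(p-1)}{N-p}\ \text{ if }p<N.
\end{equation}
We shall apply \eqref{emb} with $r=p/\beta$, for which $p(1+\frac rN)=pq/\beta$. For $1<p<N$ we also put
\begin{equation}\label{alpha}
\alpha=\frac{N-p}{p-1}.\qquad\text{Then}\quad\alpha(2-p)-p=\alpha-N,\quad\text{and}\quad\alpha<N\iff p>p_*.
\end{equation}

Finally, recall that for a compact set $F\subset\Omega$,
\[
\capp(F,\Omega)=\inf\Big\{\int_\Omega|D\psi|^p\,dx:\ \psi\in C_o^\infty(\Omega),\ \psi\ge1\text{ on }F\Big\};
\]
see \cite[Chapter~2]{HKM}. The denominator of $\delta(\rho)$ equals $c\rho^{N-p}$. Poincar\'e's inequality gives $|K_\rho\setminus E|\le C\delta(\rho)\rho^N$, and for $p>N$ one has $\delta\ge c$. Multiplying a competitor for $\delta(\rho)$ by a cut-off function at scale $r\le\rho$, and using the inequalities of Poincar\'e and Sobolev respectively, we find
\begin{equation}\label{doub}
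\delta(r)\le C\Big(\frac\rho r\Big)^N\delta(\rho),\qquad\text{and}\qquad A(r)\le C\Big(\frac\rho r\Big)^\alpha A(\rho)\ \text{ if }p<N.
\end{equation}
Hence, for each $\sigma\in(0,1)$,
\begin{equation}\label{sumint}
C_\sigma^{-1}A(\sigma\rho)\le W(\sigma\rho,\rho)\le C_\sigma A(\rho).
\end{equation}

\section{Auxiliary Lemmas}\label{S3}
In this section $p>p_*$, and $w$ is a sub-solution which satisfies \eqref{vanish} and $0\le w\le\mu$ in the cylinder indicated. Thus $v=\mu-w$ is a non-negative super-solution.

\begin{lemma}\label{Lcap}
Let $\theta,m>0$, and let the cylinder be $K_{4\rho}\times[t_1,t_2]$ with $t_2-t_1=\theta m^{2-p}\rho^p$. If the average of $v(\cdot,t)$ over $K_{3\rho}$ is at most $m$ for all $t\in[t_1,t_2]$, then
\[
\mu A(\rho)\le C_\theta\,m,
\]
where $C_\theta$ depends only on $\theta$ and the data.
\end{lemma}
\begin{proof}
By scaling we may take $\rho=m=1$. In this proof constants may depend on $\theta$, and time integrals are over $(t_1,t_2)$. Let $V=1+v$, and let $\zeta\in C_o^\infty(K_3)$ with $0\le\zeta\le1$. The test function $V^{-\epsilon}\zeta^p$ and Young's inequality give
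\begin{equation}\label{cacc}
\begin{aligned}
\iint V^{-1-\epsilon}|DV|^p\zeta^p&\le C\int_{K_3}V^{1-\epsilon}(x,t_2)\,dx+C\iint V^\beta|D\zeta|^p\\
&\le C+C\iint V^\beta|D\zeta|^p.
\end{aligned}
\end{equation}
Apply \eqref{emb} to $f=V^{\beta/p}\zeta$, noting that $f^{p/\beta}\le V$. For $2\le r_1<r_2\le3$ and a standard choice of $\zeta$, we obtain
\[
\iint_{K_{r_1}}V^q\le C+\frac C{(r_2-r_1)^p}\iint_{K_{r_2}}V^\beta\le\frac12\iint_{K_{r_2}}V^q+\frac C{(r_2-r_1)^{Nq}}.
\]
Since $V$ is bounded, the usual iteration over the radii yields $\iint_{K_2}V^q\le C$. Moreover,
\[
|DV|^{p-1}\le V^{-1-\epsilon}|DV|^p+V^{(1+\epsilon)(p-1)}.
\]
Therefore \eqref{cacc} and \eqref{expo} imply
\[
\iint_{K_{3/2}}\big(|Dv|^{p-1}+v^{p-1}\big)\le C.
\]

Now let $\zeta\in C_o^\infty(K_{3/2})$ equal one on $\overline K_1$, and test the inequality for $w$ with $w\zeta^p$. As $w^2(\cdot,t_1)-w^2(\cdot,t_2)\le2\mu v(\cdot,t_2)$, we get
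\[
C_o\iint|Dv|^p\zeta^p\le\mu\int_{K_3}v(x,t_2)\,dx+pC_1\mu\iint|Dv|^{p-1}|D\zeta|\le C\mu.
\]
Together with $v^p\le\mu v^{p-1}$, this gives $\iint|D(\zeta v)|^p\le C\mu$. By \eqref{vanish}, for a.e. $t$ the function $\zeta v/\mu=\zeta-\zeta w/\mu$ is a limit in $W^{1,p}$ of functions in $C_o^\infty(K_{3/2})$ that equal one on $\overline K_1\setminus E$. Hence $\mu^p\delta(1)\le C\mu$.
\end{proof}

\begin{lemma}\label{Lone}
There are $\eta\in(0,\frac12)$ and $\Lambda>0$, depending only on the data, with the following property. If $A(\rho)>0$ and the cylinder is
\[
K_{3L\rho}\times\big[t-\Lambda(\mu A(\rho))^{2-p}\rho^p,\,t\big],
\]
then $w(\cdot,t)\le\mu(1-\eta A(\rho))$ a.e. in $K_\rho$.
\end{lemma}
\begin{proof}
Put $c_1=3^pc_o$, $\theta=c_1/8$, $m=\mu A(\rho)/(2C_\theta)$ and $\Lambda=c_1(2C_\theta)^{p-2}$. The height of the cylinder is then $h=c_1m^{2-p}\rho^p$. By Lemma~\ref{Lcap}, the average of $v(\cdot,s)$ over $K_{3\rho}$ exceeds $m$ for some $s\in[t-\frac{15}{16}h,t-\frac{13}{16}h]$. Theorem~\ref{WH}, with radius $3\rho$, gives $v(\cdot,t)\ge\eta_om$ a.e. in $K_{3\rho}$.
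\end{proof}

\section{Proof of Theorem~\ref{T1}}\label{S4}
\subsection{The First Step}
Let $w$ be the zero extension of $(u-k)_+$ to $Q_R(\omega)$, as in Lemma~\ref{Lext}. Choose $\sigma\in(0,\frac1{3L}]$, depending only on the data, so that the numbers
\[
\tau_j=\Lambda\,4^{j(p-2)_+}\sigma^{jp}\qquad\text{satisfy}\qquad\sum_{j\ge1}\tau_j\le\frac12 .
\]
For $j\ge0$ set
\[
\rho_j=\sigma^jR,\qquad s_j=t_o-\Big(1-\sum_{i=1}^j\tau_i\Big)\omega^{2-p}R^p.
\]
Let $\mu_0=\omega$, and for $j\ge1$ let
\[
\mu_j=\begin{cases}\mu_{j-1}\big(1-\eta A(\rho_j)\big)&\text{if }A(\rho_j)\ge2^{-j},\\ \mu_{j-1}&\text{otherwise.}\end{cases}
\]
We claim that
\begin{equation}\label{claim}
w\le\mu_j\quad\text{in }K_{\rho_j}\times(s_j,t_o].
\end{equation}
For $j=0$ this is the hypothesis.

\subsection{The Induction}
Assume \eqref{claim} for $j-1$. If $A(\rho_j)<2^{-j}$, there is nothing to prove. Otherwise, since $\mu_{j-1}\ge2^{-j}\omega$, we have $4^{-j}\omega\le\mu_{j-1}A(\rho_j)\le\omega$. Whatever the sign of $2-p$, it follows that
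\[
\Lambda\big(\mu_{j-1}A(\rho_j)\big)^{2-p}\rho_j^p\le\tau_j\,\omega^{2-p}R^p=s_j-s_{j-1}.
\]
Thus Lemma~\ref{Lone} applies at every $t\in(s_j,t_o]$, and \eqref{claim} follows.

The skipped scales contribute at most $\sum_{j\ge1}2^{-j}=1$ to $\sum A(\rho_j)$. Hence
\[
\mu_j\le\omega\exp\Big\{\eta-\eta\sum_{i=1}^jA(\rho_i)\Big\}.
\]
If $\rho_{j+1}<\rho\le\rho_j$, then $Q_{\rho,R}(\omega)\subset K_{\rho_j}\times(s_j,t_o]$, and by \eqref{sumint}
\[
W(\rho,R)\le\log\frac1\sigma+C_\sigma\sum_{i=1}^jA(\rho_i).
\]
This proves \eqref{up}.

To obtain \eqref{osc}, apply \eqref{up} to $u$ with $k=\max\{\sup g,\inf u\}$, and to $-u$ with $k=-\min\{\inf g,\sup u\}$. The extrema are taken over $Q_R(\omega)\cap S_T$ for $g$, and over $Q_R(\omega)\cap E_T$ for $u$. If $\inf u\ge\sup g$ or $\sup u\le\inf g$, one of the two bounds already gives \eqref{osc}. Otherwise we add them.\qed

\section{Proof of Theorem~\ref{T2}}\label{S5}
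\subsection{The First Step}
Let $\mathcal Q=K_1\times(-1,0]$ and $\mathcal Q'=K_{1/2}\times(-\frac12,0]$.

\begin{lemma}\label{LKM}
Let $p_*<p\le N$, $M\ge1$ and $\chi\in(0,1]$, and assume $M^{p-1}\delta(1)\le\chi$. Let $z:\mathcal Q\to[0,M]$ be a measurable function which is a sub-solution in $(K_1\cap E)\times(-1,0]$, and put $Y=\iint_{\mathcal Q}z^q$. Then
\begin{align}
\iint_{\mathcal Q'}(z-1)_+^q&\le C(Y+\chi)^{1+\frac pN}+C\chi,\label{KM1}\\
\big|[z(\cdot,0)>1]\cap K_{1/2}\big|&\le C(Y+\chi),\label{KM2}
\end{align}
with $C$ depending only on the data.
\end{lemma}
\begin{proof}
Choose $h\in C_o^\infty(K_{3/2})$ with $h\ge1$ on $\overline K_1\setminus E$ and $\int|Dh|^p\le C\chi M^{1-p}$. The function $\psi=\min\{1,(2-4h)_+\}$ vanishes near $\overline K_1\setminus E$. By \eqref{expo}, Sobolev's inequality applies to $h$ with the exponent $\frac{pq}{p-1}$. Therefore
\begin{equation}\label{psi}
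M^{p-1}\int|D\psi|^p\,dx\le C\chi,\qquad M^q\,\big|[\psi<1]\big|\le C\chi^{\frac q{p-1}}\le C\chi.
\end{equation}
Let $\vp=\zeta\psi$, where $\zeta$ is a standard cut-off function which equals one on $\mathcal Q'$ and vanishes near the parabolic boundary of $\mathcal Q$. Set
\[
y=(z-\tfrac12)_+,\qquad f(y)=1-(1+y)^{-\epsilon}+\frac yM,\qquad F(y)=\int_0^yf(s)\,ds.
\]
Since $0\le f(y)\le2$, the test function $f(y)\vp^p$ gives
\begin{align*}
\sup_t\int F(y)\vp^p\,dx&+\iint\Big[\epsilon(1+y)^{-1-\epsilon}+\frac1M\Big]|Dy|^p\vp^p\\
&\le C\iint_{\mathcal Q}y+C\iint_{\mathcal Q}|Dy|^{p-1}\vp^{p-1}\big(1+|D\psi|\big).
\end{align*}
We apply Young's inequality to the two parts of the last integral. The part without $D\psi$ is absorbed by the first term in square brackets, and leaves $C\iint_{[y>0]}(1+y)^{(1+\epsilon)(p-1)}$. The other part is absorbed by the second term, and leaves $CM^{p-1}\int|D\psi|^p$. On $[y>0]$ we have $1+y\le2z$. By \eqref{expo} and \eqref{psi}, we conclude that
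\begin{equation}\label{en}
\sup_t\int F(y)\vp^p\,dx+\iint(1+y)^{-1-\epsilon}|Dy|^p\vp^p\le C(Y+\chi).
\end{equation}
As $F(y)\ge c(1+y)$ for $y\ge\frac14$, inequalities \eqref{en} and \eqref{psi} give \eqref{KM2}.

Next let $G=\big((1+y)^{\beta/p}-(5/4)^{\beta/p}\big)_+$. Then
\[
|DG|^p\le(1+y)^{-1-\epsilon}|Dy|^p,\qquad G^p\le C\min\{z^q,M^{p-1}\},\qquad G^{p/\beta}\le CF(y).
\]
Hence both $\iint|D(G\vp^p)|^p$ and $\sup_t\int(G\vp^p)^{p/\beta}dx$ are at most $C(Y+\chi)$. By \eqref{emb},
\[
\iint(G\vp^p)^{pq/\beta}\le C(Y+\chi)^{1+\frac pN}.
\]
On $\mathcal Q'\cap[z>1]\cap[\psi=1]$ the integrand is at least $cz^q$. On $[\psi<1]$ we use $z\le M$ and \eqref{psi}. This proves \eqref{KM1}.
\end{proof}

\subsection{The Induction}
Set $u=0$ outside $E_T$. We shall choose $\sigma\in(0,\frac12]$, $\kappa\in(0,1)$ and $\chi\in(0,\kappa]$, in this order and in terms of the data. Put $\ell=\chi^{-1/(p-1)}$, and require $\ell\delta_o^{1/(p-1)}\le\frac12$.

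Let $\rho_j=\sigma^jR$, and define $J\ge0$ by $\rho_{J+1}<2\rho\le\rho_J$. Starting from $e_0=\frac12$ and $\mu_0=2\omega$, set
\[
d_j=e_j\mu_j,\qquad\mu_{j+1}=\mu_j-d_j,\qquad e_{j+1}=\max\big\{\tfrac12e_j,\ \ell A(\rho_{j+1})\big\}.
\]
Then $d_0=\omega$, and $\ell A(\rho_j)\le e_j\le\frac12$ for $0\le j\le J$. By \eqref{doub}, for $j<J$ we have
\begin{equation}\label{ratio}
\frac14\le\frac{d_{j+1}}{d_j}\le D_\sigma,
\end{equation}
where $D_\sigma$ depends only on $\sigma$ and the data, and $D_\sigma=C\sigma^{-\alpha}$ if $p<N$. By \eqref{alpha},
\[
\Big(\frac{d_{j+1}}{d_j}\Big)^{2-p}\sigma^p\le\begin{cases}4^{p-2}\sigma^p&\text{if }p\ge2,\\ C\sigma^{N-\alpha}&\text{if }p<2.\end{cases}
\]
Since $p>p_*$, we can fix $\sigma$ so that the right-hand side is at most $\frac12$.

Define
\[
z_j(x,t)=\frac1{d_j}\big(\mu_j-u(\rho_jx,\,t_o+d_j^{2-p}\rho_j^pt)\big)_+,\qquad Y_j=\iint_{\mathcal Q}z_j^q.
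\]
In these variables $Q_{\rho_j}(d_j)$ becomes $\mathcal Q$, and $Q_{\rho_{j+1}}(d_{j+1})$ becomes a subset of $\mathcal Q'$. Lemma~\ref{LKM} applies to $z_j$ with $M=1/e_j$, because $e_j^{1-p}\delta(\rho_j)\le\ell^{1-p}=\chi$. Moreover, $(\mu_{j+1}-u)_+$ corresponds to $d_j(z_j-1)_+$. Thus \eqref{KM1} and \eqref{ratio} give
\[
Y_{j+1}\le C_2\big[(Y_j+\chi)^{1+\frac pN}+\chi\big]\qquad(0\le j<J),
\]
where $C_2\ge1$ depends only on the data.

Choose $\kappa$ so that $C_2(2\kappa)^{1+p/N}\le\frac12\kappa$ and $4C\kappa\le\sigma^N$, with $C$ as in \eqref{KM2}. Then take $\chi=\kappa/(2C_2)$. With these choices, $Y_j\le\kappa$ implies $Y_{j+1}\le\kappa$. Since $z_0\le2$, and $z_0$ vanishes where $u\ge2\omega$, we have $Y_0\le C(\nu+\delta_o)$. This is at most $\kappa$ if $\nu$ and $\delta_o$ are small. Hence $Y_J\le\kappa$, and by \eqref{KM2}
\[
\big|[u(\cdot,t_o)<\mu_{J+1}]\cap K_\rho\big|\le2C\kappa\rho_J^N\le\tfrac12|K_\rho|.
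\]
The rest of $K_\rho$ lies in $E$, because $\mu_{J+1}>0$.

It remains to estimate $\mu_{J+1}$. Summing $e_j\le\frac12e_{j-1}+\ell A(\rho_j)$ and using \eqref{sumint}, we find
\[
\sum_{j=0}^Je_j\le1+2\ell\sum_{j=1}^JA(\rho_j)\le1+2\ell C_\sigma W(\rho,R).
\]
Therefore, with $\Gamma=4\ell C_\sigma$,
\[
\mu_{J+1}=2\omega\prod_{j=0}^J(1-e_j)\ge2\omega\exp\Big\{-2\sum_{j=0}^Je_j\Big\}\ge\frac\omega4\,e^{-\Gamma W(\rho,R)}.
\]
This proves Theorem~\ref{T2}.\qed

\subsection{Proof of the Corollaries}
For Corollary~\ref{C1}, let $h=\nu2^{p-3}R^p$. Let $g(t)$ equal $1$ for $t\le t_o-2h$, equal $0$ for $t\ge t_o-h$, and be affine in between. Testing with $(u-1)_+$ and $(-u)_+$ shows that $0\le u\le1$. Testing with $u-1$ shows that $u=1$ for $t\le t_o-2h$. The lower bound now follows from Theorem~\ref{T2} with $\omega=\frac12$. For the upper bound, use \eqref{up} with $k=0$, $\omega=1$ and the radius $R'=\min\{R,h^{1/p}\}$. Since $R'$ is comparable to $R$, replacing it by $R$ changes only the constant.

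For Corollary~\ref{C2}, suppose first that $x_o$ is a Wiener point. Let $\omega=1+\sup|u|+\sup|g|$, and let $R$ be small. Apply \eqref{up} to $\pm u$, with $k$ equal to the supremum of $\pm g$, in the cylinder whose top is at $\min\{T,t_o+\frac14\omega^{2-p}R^p\}$. Then let $\rho\to0$, and afterwards $R\to0$.

If instead $W(0,1)<\infty$, then $\delta(s)\to0$ as $s\to0$ by \eqref{sumint}, and so $p\le N$. For small $R$, Corollary~\ref{C1} gives $\limsup_{x\to x_o}u(x,t_o)>0=g(t_o)$.\qed

\section{Proof of Theorem~\ref{T3}}\label{S6}
Here $1<p\le p_*$, so that $p<2\le N\le\alpha$. Apart from $\alpha$, the notation of this section is independent of the previous ones. We write $B_r(y)$ for open balls, and $B_r=B_r(0)$.

The complement of $E$ will contain a sequence of small balls accumulating at the origin. We construct a super-solution which is at least $1$ on their boundaries at all times, and yet is small between them at $t=1$. The construction exploits the fact that the $p$-harmonic function $|x|^{-\alpha}$ fails to be integrable at the origin exactly when $p\le p_*$.

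\subsection{A Radial Profile}
Let $m>0$ be a parameter, and put
\[
n=m+2-p,\qquad\eta=\frac2m+\frac1{m^2}.
\]
For $\xi>0$ and $\theta\ge0$ define $\lambda=\max\{\xi^{1/m},\theta^{1/n}\}$ and
\[
f(\xi,\theta)=\lambda\Big[1+\frac{p-1}m\Big(1-\frac\theta{\lambda^n}\Big)\Big],\qquad
\phi(\xi,\theta)=\lambda^{p-1}\Big[1+\frac1n\Big(1-\frac\xi{\lambda^m}\Big)\Big].
\]
These functions are locally Lipschitz. In the region where $\lambda=\theta^{1/n}$, we have $f=\lambda$, $f_\xi=0$ and $f_\theta=-\phi_\xi=\frac1n\lambda^{1-n}$. In the region where $\lambda=\xi^{1/m}$, we have $\phi=\lambda^{p-1}$, $\phi_\xi=-f_\theta=\frac{p-1}m\lambda^{1-n}$, and
\[
\xi f_\xi=\frac\lambda m\Big[1+\frac{p-1}m\Big(1+(n-1)\frac\theta{\lambda^n}\Big)\Big].
\]
Consequently, almost everywhere,
\begin{equation}\label{fphi}
\begin{gathered}
f_\theta+\phi_\xi=0,\qquad0\le\xi f_\xi\le\eta\lambda,\qquad|f_\theta|\le\frac\eta\xi\,\lambda^{p-1},\\
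\lambda\le f\le(1+\eta)\lambda,\qquad\lambda^{p-1}\le\phi\le(1+\eta)\lambda^{p-1}.
\end{gathered}
\end{equation}
For a second parameter $\xi_o\ge1$, let
\[
\xi(r)=\xi_o+\alpha^{1-p}\int_r^1s^{N-1-\alpha}\,ds,\qquad0<r\le1.
\]
Since $\alpha\ge N$,
\begin{equation}\label{xi}
\begin{gathered}
r|\xi'|=\alpha^{1-p}r^{N-\alpha}=\alpha^{1-p}+(\alpha-N)(\xi-\xi_o)\le\alpha\xi,\\
\xi(r)\ge\alpha^{1-p}\log\frac1r .
\end{gathered}
\end{equation}

\begin{lemma}\label{Lrad}
For $0<|y|\le1$ and $\theta\ge0$, let
\[
Z(y,\theta)=|y|^{-\alpha}f(\xi(|y|),\theta),\qquad b(\theta)=f(\xi_o,\theta).
\]
Then $Z\ge b$, with equality for $|y|=1$, and $|b'|\le\eta b^{p-1}/\xi_o$. There is a measurable function $a(y,\theta)$, with $(1+\eta)^{-2}\le a\le(1+\eta)^2$, such that $\mathbf V=a|DZ|^{p-2}DZ$ is locally Lipschitz and
\[
-Z_\theta-\dvg\mathbf V\ge\eta\,b^{p-1},\qquad|\mathbf V|\le(1+2\eta)(\alpha b)^{p-1}\ \text{ for }|y|=1.
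\]
\end{lemma}
\begin{proof}
The first assertions follow from \eqref{fphi}. Write $r=|y|$, and evaluate $f$, $\phi$ and $\lambda$ at $(\xi(r),\theta)$. Define
\[
\mathbf V=-\alpha^{p-1}\big(r^{-N}\phi+\eta\,b^{p-1}\big)\,y.
\]
The bound for $|y|=1$ follows from \eqref{fphi}. By the definition of $\xi(r)$,
\[
\dvg\mathbf V=r^{-\alpha}\phi_\xi-\eta N\alpha^{p-1}b^{p-1},\qquad\text{while}\qquad-Z_\theta=r^{-\alpha}\phi_\xi.
\]
This gives the differential inequality. Since $(\alpha+1)(p-1)=N-1$, we also have
\[
|DZ|^{p-2}DZ=-\alpha^{p-1}r^{-N}\big(f+\alpha^{-1}r|\xi'|f_\xi\big)^{p-1}y.
\]
Thus $\mathbf V=a|DZ|^{p-2}DZ$ with
\[
a=\frac{\phi+\eta\,r^Nb^{p-1}}{\big(f+\alpha^{-1}r|\xi'|f_\xi\big)^{p-1}}.
\]
By \eqref{fphi}, \eqref{xi} and $b\le f$, both the numerator and the denominator lie between $\lambda^{p-1}$ and $(1+\eta)^2\lambda^{p-1}$.
\end{proof}

\subsection{A Junction}
Fix $e\in\rr^N$ with $|e|=\frac12$. For $0<\sigma<\frac1{16}$ let
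\[
P=B_1\setminus\big(\overline B_\sigma\cup\overline B_\sigma(e)\big),
\]
and let $\mathbf n$ be the outer normal to $P$.

\begin{lemma}\label{Ljun}
There is a constant $C_*=C_*(N,p)$ with the following property. For every sufficiently small $\sigma$ there are $\kappa>0$ and $H\in C^1(\overline P)$ such that $0\le H\le2$, $-\Delta_pH=\kappa$ in $P$, and
\begin{align*}
&H=0,\quad|DH|\le C_*\sigma^\alpha&&\text{on }\partial B_1,\\
&H=1,\quad\partial_{\mathbf n}H\ge\frac1{2\sigma}&&\text{on }\partial B_\sigma\cup\partial B_\sigma(e).
\end{align*}
\end{lemma}
\begin{proof}
Let $G$ be the $p$-harmonic function in $P$ with these boundary values, extended by $1$ to the two small balls. As $G$ minimizes the energy, $\int|DG|^p\le C\sigma^{N-p}$. Let $l$ be the minimum of $G$ on the connected set
\[
S=\overline B_{3/4}\setminus\big(B_{1/8}\cup B_{1/8}(e)\big).
\]
By the minimum principle, $G\ge l$ on $\overline B_{3/4}$. Testing with $\min\{G,l\}-lG$, we obtain
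\[
l^p\capp(\overline B_{3/4},B_1)\le\int_{[G<l]}|DG|^p\,dx=l\int|DG|^p\,dx.
\]
Hence $l\le C\sigma^\alpha$. Harnack's inequality then gives $G\le C\sigma^\alpha$ on $S$, with $C$ independent of $\sigma$. For small $\sigma$, comparison with radial $p$-harmonic functions yields
\begin{align*}
G(x)&\le C\sigma^\alpha(|x|^{-\alpha}-1)&&\text{for }\tfrac34\le|x|\le1,\\
G(x)&\le\tfrac12+\tfrac12\sigma^\alpha|x-z|^{-\alpha}&&\text{for }\sigma\le|x-z|\le\tfrac18,\quad z\in\{0,e\}.
\end{align*}
So $|DG|\le C\sigma^\alpha$ on $\partial B_1$, and $\partial_{\mathbf n}G\ge\frac\alpha{2\sigma}\ge\frac1\sigma$ on the small spheres.

Now fix $\sigma$, and let $H_\kappa$ solve $-\Delta_pH_\kappa=\kappa$ in $P$ with the same boundary values. For $0\le\kappa\le1$, these functions are non-negative and have uniformly H\"older continuous gradients on $\overline P$ \cite{Lieb}. By compactness and uniqueness, $H_\kappa\to G$ in $C^1(\overline P)$ as $\kappa\to0$. We take $H=H_\kappa$ with $\kappa$ small.
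\end{proof}

\subsection{The Domain and the Super-Solution}
We choose the parameters in the following order.

\smallskip\noindent\emph{The number $m$.} In case (i), take $m$ so large that $(1+\eta)^2\le1+\varepsilon$. In case (ii), where $\alpha>N$, take $m$ so small that $\frac{\alpha-N}m\ge2(N-p)q_o$. Put
\[
M=2\alpha(1+2\eta)^{\frac1{p-1}}.
\]

\noindent\emph{The number $\sigma$.} By \eqref{alpha}, $\alpha\ge\frac p{2-p}>\frac pn$. So we can fix $\sigma$, and with it $\kappa$ and $H$ from Lemma~\ref{Ljun}, such that
\begin{equation}\label{sig}
C_*(1+\eta)\sigma^{\alpha-\frac pn}\le\frac12,\qquad\sigma^{-p}\ge\max\{4(1+\eta),\,2^m\}.
\end{equation}

\noindent\emph{The number $\xi_o$.} Take
\begin{equation}\label{xio}
\xi_o=\max\Big\{2M,\ \frac{4M\eta}{\kappa\sigma^p}\Big\}.
\end{equation}

\noindent\emph{The radii.} For a large integer $J$ and $j\ge0$, define $r_j\in(0,\frac12)$ by
\[
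r_j^\alpha=\frac1{(j+J)\log(j+J)}\ \text{ in case (i)},\qquad r_j^{(N-p)q_o}=\frac1{j+J}\ \text{ in case (ii)},
\]
and put
\[
\beta_j=r_j^\alpha\,\xi(r_j)^{-1/m}.
\]
By \eqref{xi}, with $C$ independent of $j$ and $J$,
\[
\beta_j\le\frac C{(j+J)[\log(j+J)]^{1+1/m}}\ \text{ in case (i)},\qquad\beta_j\le\frac C{(j+J)^2}\ \text{ in case (ii)}.
\]
Again by \eqref{xi}, we have $(r_{j+1}/r_j)^{\alpha(1+1/m)}\le\beta_{j+1}/\beta_j\le1$. Hence we can fix $J$ so that
\begin{equation}\label{beta}
\frac12\le\frac{\beta_{j+1}}{\beta_j}\le1\ \text{ for all }j,\qquad2M(1+\eta)\,\xi_o^{1/m}\sum_{j\ge0}\beta_j\le\frac12.
\end{equation}

For $j\ge0$ let
\[
\rho_j=\sigma^j,\quad x_j=\rho_je,\quad P_j=\rho_jP,\quad D_j=B_{\rho_{j+1}}(x_j),\quad F_j=\overline B_{r_j\rho_{j+1}}(x_j).
\]
The domain is
\[
E=B_1\setminus\Big(\{0\}\cup\bigcup_{j\ge0}F_j\Big).
\]
It consists of the sets $P_j$ and $D_j\setminus F_j$, and of the interfaces $\partial D_j$ and $\partial B_{\rho_{j+1}}$. For $\rho_j\le s\le\rho_{j-1}$ the cube $K_s$ contains $F_j$, so that $\delta(s)\ge c\,r_j^{N-p}$ with $c$ independent of $j$. Therefore $W(0,1)=\infty$ in case (i), and $\int_0^1[\delta(s)]^{q_o}\frac{ds}s=\infty$ in case (ii).

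For $0\le t\le1$ set
\[
\theta_j(t)=(1-t)\,\beta_j^{p-2}\rho_{j+1}^{-p},\qquad b_j(t)=\beta_j\,b(\theta_j(t)),\qquad c_j(t)=M\sum_{i<j}b_i(t),
\]
and define
\[
v(x,t)=\begin{cases}
c_j(t)+Mb_j(t)\,H(x/\rho_j)&\text{if }x\in\overline P_j,\\[4pt]
c_{j+1}(t)-b_j(t)+\beta_j\,Z\Big(\dfrac{x-x_j}{\rho_{j+1}},\theta_j(t)\Big)&\text{if }x\in\overline D_j\setminus\operatorname{int}F_j.
\end{cases}
\]
On $\partial D_j$ and on $\partial B_{\rho_{j+1}}$, the formulas from both sides give $c_{j+1}(t)$. Thus $v$ is Lipschitz on $(\overline E\setminus B_r)\times[0,1]$ for every $r>0$. We let the coefficient $a(x,t)$ be $1$ in each $P_j$. In $D_j\setminus F_j$ we let it be the coefficient of Lemma~\ref{Lrad}, evaluated at the same arguments as $Z$. It satisfies the bounds required in Theorem~\ref{T3}.

\begin{lemma}\label{Lsup}
The function $v$ satisfies $v_t-\dvg(a|Dv|^{p-2}Dv)\ge0$ weakly in $E\times(0,1)$. Moreover:
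\begin{itemize}
\item[(a)] $v\ge0$, and $v\ge1$ on $\partial F_j\times[0,1]$ for all $j$;
\item[(b)] for every $t_1<1$ there is $r>0$ such that $v\ge1$ in $(E\cap B_r)\times[0,t_1]$;
\item[(c)] $v(\cdot,1)\le\frac12$ in $P_j$ for all $j$.
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{fphi}, $b_j$ lies between $\tilde b_j$ and $(1+\eta)\tilde b_j$, where
\begin{equation}\label{bt}
\tilde b_j(t)=\max\Big\{\xi_o^{1/m}\beta_j,\ \big[(1-t)\,\beta_j^m\rho_{j+1}^{-p}\big]^{1/n}\Big\}.
\end{equation}
Since $m<n$, it follows from \eqref{beta} that
\begin{equation}\label{bratio}
\frac1{2(1+\eta)}\le\frac{b_{j+1}}{b_j}\le(1+\eta)\,\sigma^{-p/n}.
\end{equation}
Put $h_j=b_j^{p-1}\rho_{j+1}^{-p}$. By \eqref{bratio} and \eqref{sig}, $h_{j+1}\ge2h_j$. Lemma~\ref{Lrad} gives $|b_j'|\le\eta h_j/\xi_o$, and so
\[
\sum_{i\le j}|b_i'|\le\frac{2\eta}{\xi_o}\,h_j.
\]

Let $\mathbf X=a|Dv|^{p-2}Dv$. In $P_j$, by Lemma~\ref{Ljun} and \eqref{xio},
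\[
v_t-\dvg\mathbf X\ge-2M\sum_{i\le j}|b_i'|+\kappa M^{p-1}\sigma^ph_j\ge\Big(\kappa\sigma^p-\frac{4M\eta}{\xi_o}\Big)h_j\ge0.
\]
In $D_j\setminus F_j$, by Lemma~\ref{Lrad} and \eqref{xio},
\[
v_t-\dvg\mathbf X\ge-M\sum_{i\le j}|b_i'|+\eta h_j\ge\eta\Big(1-\frac{2M}{\xi_o}\Big)h_j\ge0.
\]

We now integrate by parts in each piece. It remains to check that on every interface, the outer normal components of $\mathbf X$ from the two sides have a non-negative sum. From the side of $P_j$, on both $\partial D_j$ and $\partial B_{\rho_{j+1}}$, Lemma~\ref{Ljun} gives
\[
\mathbf X\cdot\mathbf n\ge\Big(\frac{Mb_j}{2\rho_{j+1}}\Big)^{p-1}.
\]
From the other side of $\partial D_j$, Lemma~\ref{Lrad} and the definition of $M$ give
\[
|\mathbf X|\le(1+2\eta)\Big(\frac{\alpha b_j}{\rho_{j+1}}\Big)^{p-1}=\Big(\frac{Mb_j}{2\rho_{j+1}}\Big)^{p-1}.
\]
From the other side of $\partial B_{\rho_{j+1}}$, Lemma~\ref{Ljun}, \eqref{bratio} and \eqref{sig} give
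\[
|\mathbf X|\le\Big(\frac{C_*\sigma^\alpha Mb_{j+1}}{\rho_{j+1}}\Big)^{p-1}\le\Big(\frac{Mb_j}{2\rho_{j+1}}\Big)^{p-1}.
\]
Hence $v$ is a super-solution.

By construction, $v\ge c_j\ge0$ in $E\cap B_{\rho_j}$. On $\partial F_j$, since $c_{j+1}\ge b_j$ and $f\ge\xi^{1/m}$, we have $v\ge\beta_jr_j^{-\alpha}\xi(r_j)^{1/m}=1$. This is (a).

By \eqref{sig} and \eqref{beta}, the sequence $\beta_j^m\rho_{j+1}^{-p}$ is non-decreasing. So \eqref{bt} bounds $b_j$ from below by a positive constant on $[0,t_1]$, uniformly in $j$. Thus $c_j\to\infty$ uniformly on $[0,t_1]$, which gives (b).

Finally, $b_j(1)\le(1+\eta)\xi_o^{1/m}\beta_j$ and $v\le2M\sum_{i\le j}b_i$ in $P_j$. Hence (c) follows from \eqref{beta}.
\end{proof}

\subsection{Conclusion}
The field $a|\xi|^{p-2}\xi$ is monotone, so \eqref{CD} has a unique weak solution $u$ \cite{Lions}. Since $0\le g\le1$, we have $0\le u\le1$.

Fix $t_1<1$. By Lemma~\ref{Lsup}(b), the function $\bar v=\min\{v,1\}$, with $\bar v(0,t)=1$, is Lipschitz on $\overline E\times[0,t_1]$. By (a), and because $g$ vanishes on $\partial B_1$ and at $t=0$, we have $\bar v\ge g$ on the parabolic boundary. Therefore $(u-v)_+=(u-\bar v)_+$ belongs to $L^p(0,t_1;W^{1,p}_o(E))$, and it vanishes at $t=0$ and near $x=0$. Using it as a test function for both $u$ and $v$, we obtain
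\begin{align*}
\frac12\int_E(u-v)_+^2(x,t_1)\,dx
&\le-\int_0^{t_1}\!\!\int_Ea\big(|Du|^{p-2}Du-|Dv|^{p-2}Dv\big)\cdot D(u-v)_+\,dxdt\\
&\le0.
\end{align*}
Thus $u\le v$ for $t<1$, and by continuity also for $t=1$. By Lemma~\ref{Lsup}(c), $u(\cdot,1)\le\frac12$ on every $P_j$. These sets accumulate at the origin, and \eqref{fail} follows.\qed

\end{document}
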